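# Weak Limits of the Nonparametric Maximum Likelihood Estimator in Gaussian Mixture Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the maximum likelihood estimator $\widehat G_n$ of a Gaussian location mixture on the line, with no restriction on the number or location of its components. We derive its limit theory for a class of mixing measures with exponential or heavier tails, including the Laplace, logistic and Student laws. First, the fitted density agrees uniformly, up to $n^{-1/2}(\log n)^{\varepsilon}$, with the sinc-kernel estimator of bandwidth $(\log n)^{-1/2}$. The fitted density and posterior mean are therefore asymptotically normal and efficient at every point, which gives closed-form empirical Bayes confidence intervals. The fitted distribution function satisfies Donsker's theorem. Second, when the true mixing density has a Lipschitz logarithm, the fitted atoms asymptotically form a lattice of spacing $2\pi/\sqrt{\log n}$. The rescaled optimal transport displacement converges to a uniform law, and under a moment condition $\sqrt{\log n}\,W_r(\widehat G_n,G_*)\to\pi(r+1)^{-1/r}$.

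## 1. Introduction

Let $\varphi$ be the standard normal density. A mixing measure $G$ on $\mathbb R$ determines a mixture density and a posterior mean,
$$p_G(x)=\int\varphi(x-\theta)\,dG(\theta),\qquad m_G(x)=\mathbb E_G[\theta\mid X=x]=x+\frac{p_G'(x)}{p_G(x)} .$$
Given independent observations $X_1,\dots,X_n$ from $p_{G_*}$, the nonparametric maximum likelihood estimator (NPMLE) of Kiefer and Wolfowitz (1956) is
$$\widehat G_n\in\operatorname*{arg\,max}_{G}\sum_{i=1}^n\log p_G(X_i),$$
where $G$ ranges over all probability measures. It is a finite mixture whose order is chosen by the likelihood, and it has no tuning parameter. We ask what its errors converge to, both for the observable quantities $p_G,m_G$ and for the latent measure $G$.

### 1.1 Related literature

Rates are well understood. Hellinger bounds go back to Ghosal and van der Vaart (2001) and Zhang (2009), and have been sharpened by Hundrieser and Manole (2026) and Wang and Li (2026). Jiang and Zhang (2009) bound the average error of the posterior mean. For logarithmic Wasserstein rates, see Nguyen (2013), Dedecker and Michel (2013), and Soloff et al. (2025). Polyanskiy and Wu (2020) show that $\widehat G_n$ has $O(\log n)$ atoms under sub-Gaussian tails.

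The available limit distributions concern a finitely supported truth and a bounded parameter space. Le, Pham, Rinaldo and Ho (2026), our starting point, fix an upper bound on the number of components. They obtain the joint weak limit of the density error and $n^{1/4}W_2(\widehat G_n,G_*)$, and use it to justify a bootstrap. Azaïs et al. (2009) and Zhang and Volgushev (2026) obtain limits for the nonparametric likelihood ratio. These arguments rest on a Donsker class of normalized scores, and Zhang and Volgushev show that this property fails once $G_*$ has infinite support.

For Poisson mixtures with suitable infinitely supported $G_*$, Lambert and Tierney (1984) proved that fitted and empirical probabilities differ by $o_P(n^{-1/2})$. Van de Geer (1997) treats smooth functionals under abstract conditions. Zhang and Volgushev (2026) list the Gaussian analogue of the Lambert–Tierney theorem as open. To our knowledge, no limit law for the fitted density, posterior mean or mixing measure of the Gaussian NPMLE is known at any infinitely supported $G_*$. The empirical Bayes intervals of Ignatiadis and Wager (2022) use other constructions.

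### 1.2 Contributions

Put $T=\sqrt{\log n}$. We show that the NPMLE reproduces the data at frequencies below $T$ and discards them above $T$. Consequently,
$$\sqrt{\frac nT}\,\{p_{\widehat G_n}(x)-p_{G_*}(x)\}\rightsquigarrow N\Big(0,\frac{p_{G_*}(x)}\pi\Big),\qquad \sqrt{\frac n{T^3}}\,\{m_{\widehat G_n}(x)-m_{G_*}(x)\}\rightsquigarrow N\Big(0,\frac1{3\pi p_{G_*}(x)}\Big).$$
Both limits are centered, and both variances are optimal. We also prove the Gaussian analogue of the Lambert–Tierney theorem, uniformly over intervals.

For the mixing measure, let $M_n$ be the monotone map transporting $G_*$ to $\widehat G_n$, and let $\vartheta\sim G_*$ be independent of the data. We prove
$$T\{M_n(\vartheta)-\vartheta\}\rightsquigarrow\mathrm{Unif}[-\pi,\pi],\qquad TW_1(\widehat G_n,G_*)\xrightarrow{P}\frac\pi2,\qquad TW_2(\widehat G_n,G_*)\xrightarrow{P}\frac\pi{\sqrt3}.$$
These results require the assumptions of Section 2, and the last two also require moments. Along the way we obtain a nearly parametric pointwise bound that holds for every $G_*$.

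We borrow several ideas. Counting atoms as zeros of an entire function follows Polyanskiy and Wu (2020), and regularizing the fitted density follows Jiang and Zhang (2009). The link with quadrature appears in Wu and Yang (2020). The sinc estimator is classical (Davis, 1975), and its use for normal mixtures is discussed by Kim (2014). The main new device is to multiply the first-order conditions by analytic weights, which localize them in space and frequency.

### 1.3 Organization of the article

Section 2 states the assumptions. Sections 3 and 4 treat the density and the mixing measure. Section 5 concerns inference, and Section 6 discusses what remains open. Proofs are in the appendices.

## 2. Notations and preliminaries

Throughout, $T=\sqrt{\log n}$, so $e^{T^2/2}=\sqrt n$. We write $\mathcal Fh(s)=\int e^{-isy}h(dy)$, identify densities with measures, and call the support of $\mathcal Fh$ the spectrum of $h$. The $N(0,2)$ density is $\varphi_2$, and $G(t)=G((-\infty,t])$. The symbol $W_r$ denotes the Wasserstein distance of order $r\ge1$.

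### 2.1 Mixing measures and likelihood

Let $p_*,P_*,F_*,m_*$ be the density, law, distribution function and posterior mean under $G_*$, and let $\widehat p_n,\widehat P_n,\widehat F_n,\widehat m_n$ be those under $\widehat G_n$. The empirical measure is $P_n$, with distribution function $F_n$.

By Lindsay (1983), a maximizer exists, has atoms $\widehat\theta_1<\widehat\theta_2<\cdots$ (finitely many) with weights $\widehat\pi_j$, and satisfies
$$u(\theta):=1-\frac1n\sum_{i=1}^n\frac{\varphi(X_i-\theta)}{\widehat p_n(X_i)}\ge0\quad(\theta\in\mathbb R),\qquad u(\widehat\theta_j)=0. \tag{1}$$
Taking $\theta=X_i$ gives $\widehat p_n(X_i)\ge\varphi(0)/n$.

### 2.2 Assumptions

**Assumption 2.1 (Domination).** For some $c_0>0$, $G_*(d\theta)\ge c_0\,p_*(\theta)\,d\theta$. We denote this class by $\mathcal G(c_0)$.

Since $|\varphi^{(j)}|\le C_j\varphi_2$, this assumption gives
$$|p_*^{(j)}|\le C_j\,\varphi*p_*\le C_j\,p_*/c_0. \tag{2}$$
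Thus all derivatives of $\log p_*$ are bounded, and $p_*$ decays at most exponentially.

**Assumption 2.2 (Log-Lipschitz density).** $G_*$ has a density $g$ such that $\log g$ is Lipschitz on $\mathbb R$.

Assumption 2.2 gives $g\asymp p_*$, so it implies Assumption 2.1. It is used only in Section 4.

### 2.3 Representative examples

The Laplace, logistic and Student laws satisfy Assumption 2.2, as do their convolutions with arbitrary probability measures. Assumption 2.1 also covers spike-and-slab priors with such slabs. It holds for $(1-\epsilon)G+\epsilon\,G*\mathrm{Laplace}$ for every $G$ and every $\epsilon\in(0,1]$, so it is satisfied on a set that is dense in total variation. It fails for Gaussian and for compactly supported mixing measures.

## 3. Likelihood geometry and the density weak limit

### 3.1 A pointwise bound

The first result needs no assumption on $G_*$.

**Proposition 3.1 (Pointwise localization).** There are absolute constants $C,n_0$ such that, for every $G_*$ and $n\ge n_0$, with probability at least $1-1/n$ and for all $t\in\mathbb R$,
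$$|\widehat p_n(t)-p_*(t)|+|\widehat p_n'(t)-p_*'(t)|\le T^C\Big(\sqrt{\frac{p_*(t)}n}+\frac1n\Big),\qquad \int_{[t,t+1]}u\,dG_*\le\frac{T^C}n .$$

### 3.2 The linear expansion and its Gaussian limits

Let $K_n(x)=\sin(Tx)/(\pi x)$, and let $\widetilde p_n=K_n*P_n$ be the sinc-kernel estimator.

**Theorem 3.2 (Linear expansion of the NPMLE).** For every integer $j\ge0$ and every $\varepsilon>0$, uniformly over $G_*\in\mathcal G(c_0)$,
$$\|\widehat p_n^{(j)}-\widetilde p_n^{(j)}\|_\infty=O_P\big(n^{-1/2}T^{j+\varepsilon}\big).$$

*Proof sketch.* Proposition 3.1 and the maximum principle in a strip of height $T$ give two facts. The residual $\widehat P_n-P_n$ has essentially no frequencies below $T$, and the error $\widehat p_n-p_*$ has essentially none above $T$. It remains to exclude a large oscillation at frequency close to $T$.

By (1), $\int\chi u\,d(\widehat G_n-G_*)\le0$ for every $\chi\ge0$. For analytic $\chi$, this inequality weighs the energy of the oscillation by $\operatorname{Re}\chi(x+iT)$. We choose $\chi$ so that this real part is a narrow bump. The oscillation is then bounded locally by the sampling noise in a thin frequency band. Appendix B gives the full proof.

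**Theorem 3.3 (Pointwise weak limits).** Under Assumption 2.1, for every $x$,
$$\sqrt{\frac{\pi n}{T\,p_*(x)}}\,\{\widehat p_n(x)-p_*(x)\}\rightsquigarrow N(0,1),\qquad \sqrt{\frac{3\pi n\,p_*(x)}{T^3}}\,\{\widehat m_n(x)-m_*(x)\}\rightsquigarrow N(0,1).$$
For each $c_1>0$, the convergence is uniform over $G_*\in\mathcal G(c_0)$ with $p_*(x)\ge c_1$.

**Theorem 3.4 (Donsker theorem for the NPMLE).** Under Assumption 2.1,
$$\|\widehat F_n-F_n\|_\infty=o_P(n^{-1/2}).$$
Hence $\sqrt n(\widehat F_n-F_*)$ converges weakly in $\ell^\infty(\mathbb R)$ to the $F_*$-Brownian bridge.

## 4. Lattice structure and the limit of the Wasserstein error

Because $\widehat p_n$ is accurate, $\widehat G_n$ is an almost exact quadrature rule for functions with frequencies below $T$. This forces at least $T/(2\pi)$ atoms per unit length, to first order. The next theorem shows that the likelihood uses asymptotically no more than this minimum.

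**Theorem 4.1 (The fitted atoms form a lattice).** Under Assumption 2.2, a bounded interval $J$ contains $T|J|/(2\pi)+O_P(T^{4/5})$ atoms of $\widehat G_n$. For every $\delta>0$, all but $o_P(T)$ of these atoms satisfy
$$|T(\widehat\theta_{j+1}-\widehat\theta_j)-2\pi|\le\delta,\qquad |T\widehat\pi_j-2\pi g(\widehat\theta_j)|\le\delta .$$

The monotone map $M_n=\widehat G_n^{-1}\circ G_*$ is optimal for every $W_r$.

**Theorem 4.2 (Weak limit of the transport error).** Under Assumption 2.2, the law of $T\{M_n(\vartheta)-\vartheta\}$ given the data converges weakly in probability to $\mathrm{Unif}[-\pi,\pi]$, and
$$T\sup_t|\widehat G_n(t)-G_*(t)|\xrightarrow{P}\pi\|g\|_\infty .$$
If $G_*$ has a finite moment of some order $r'>r$, then
$$\sqrt{\log n}\;W_r(\widehat G_n,G_*)\xrightarrow{P}\frac{\pi}{(r+1)^{1/r}} .$$

**Remark 4.3.** For a finite truth and bounded fitted order, the Wasserstein limit is random and depends on $G_*$ (Le et al., 2026). Here it is a universal constant, equal to the cost of rounding $\vartheta$ to a lattice. Additional smoothness of $g$ does not reduce it.

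## 5. Inference for the density and the posterior mean

Let $z$ be the upper $\alpha/2$ quantile of $Z\sim N(0,1)$.

**Corollary 5.1 (Confidence intervals).** The intervals
$$\widehat p_n(x)\pm z\sqrt{\frac{\widehat p_n(x)(\log n)^{1/2}}{\pi n}},\qquad \widehat m_n(x)\pm z\sqrt{\frac{(\log n)^{3/2}}{3\pi n\,\widehat p_n(x)}}$$
cover $p_*(x)$ and $m_*(x)$, respectively, with probability tending to $1-\alpha$, uniformly over the class in Theorem 3.3.

**Proposition 5.2 (Efficiency).** Let $G_*\in\mathcal G(2c_0)$. Let $\mathcal U$ be the intersection of $\mathcal G(c_0)$ with a sufficiently small total variation ball around $G_*$. Let $\mathcal L\ge0$ be bounded, continuous, even and nondecreasing on $[0,\infty)$. Every estimator sequence $\check m_n$ satisfies
$$\liminf_{n\to\infty}\ \sup_{G\in\mathcal U}\ \mathbb E_G\,\mathcal L\Big(\sqrt{3\pi np_G(x)/T^3}\,\{\check m_n-m_G(x)\}\Big)\ge\mathbb E\,\mathcal L(Z),$$
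and the NPMLE attains equality. The same holds for $p_G(x)$, with the normalization of Theorem 3.3.

## 6. Discussion

The single frequency $\sqrt{\log n}$ determines both the Gaussian fluctuations of the fitted density and the spacing of the fitted atoms. The relative errors in our approximations decay as powers of $\log n$, and we make no claim about their accuracy at moderate sample sizes.

Several questions remain open. For Gaussian or compactly supported $G_*$, only Proposition 3.1 applies, and we expect the cutoff to depend on the tails. Theorem 4.2 describes the transport error at a random point, and does not identify the phase of the lattice at a fixed point. The zero-counting argument is specific to one dimension.

---

## Appendix A. Background and Preliminary Results

We take $n$ large and often drop it from subscripts. Constants may change from line to line. After Section A.1 they may depend on $c_0$. An exponent in $T^C$ never depends on the order of a derivative. A quantity is *negligible* if it is $O(T^{-N})$ for every $N$, uniformly in the free variables.

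Set
$$\mu=\widehat G-G_*,\qquad D=\varphi*\mu=\widehat p-p_*,\qquad \xi=P_n-P_*,\qquad \rho=dx-P_n/\widehat p .$$
Then $u=\varphi*\rho$ and $\widehat p\rho=D-\xi$. The functions $u$ and $D$ are entire, with
$$|u(x+iy)|\le2e^{y^2/2},\qquad |D(x+iy)|\le e^{y^2/2}(\widehat p+p_*)(x). \tag{3}$$
For bounded $\chi\ge0$, condition (1) gives
$$\int\chi u\,d\mu=-\int\chi u\,dG_*\le0. \tag{4}$$

### A.1 Proof of Proposition 3.1

*Step 1: Empirical bounds.* Apply Bernstein's inequality to the intervals with endpoints among the quantiles $F_*^{-1}(i/n)$. With probability at least $1-1/n$, every interval $J$ then satisfies
$$|\xi(J)|\le C\big(T\sqrt{P_*(J)/n}+T^2/n\big).$$
We work on this event from now on.

Jensen's inequality gives $(p_G'/p_G)^2\le2\log\{\varphi(0)/p_G\}$ for every $G$. Hence $q=\max\{\widehat p,\varphi(0)/n\}$ and $\max\{p_*,\varphi(0)/n\}$ have $\sqrt2T$-Lipschitz logarithms. Since $q=\widehat p$ at the data,
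$$\rho=\{(q-p_*)\,dx-\xi\}/q. \tag{5}$$

Let $J$ have length $1/T$ and contain $x$. From $u(x)\ge0$ we get $P_n(J)\le Cq(x)$, and therefore $P_*(J)\le CT^2q(x)$. It follows that $p_*\le CT^3q$, and that $|\xi(J')|\le CT^2\sqrt{q(x)/n}$ for all subintervals $J'$ of $J$. Integrating by parts on a partition into such intervals gives, for absolutely continuous $h$,
$$\Big|\int h\,d\xi\Big|\le CT^3n^{-1/2}\int\sqrt q\,(|h|+|h'|). \tag{6}$$

*Step 2: Derivative bounds.* Let $k(x)=e^{-T^2x^2/2}\sin(T^3x)/(\pi x)$. Then $\mathcal Fk(s)=\mathbb P(|s+TZ|\le T^3)$, so each Schwartz seminorm of $(1-\mathcal Fk)e^{-s^2/2}$ is $O(n^{-10})$. For $j\le3$,
$$|k^{(j)}(x)|\le CT^{12}e^{-T^2x^2/4},\qquad |(\varphi-k*\varphi)^{(j)}(x)|\le\frac{Cn^{-10}}{1+x^2}. \tag{7}$$
Fix $t$ and put $\sigma=T^{13}$. Define
$$\chi(\theta)=\frac1{1+(\theta-t)^2/\sigma^2},\qquad v=\varphi*(\chi\mu),\qquad \Omega=(\chi q)^{-1/2},\qquad \mathcal N=\|\Omega v\|_2+n^{-2}.$$
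Since $|v|\le C\chi$, $\mathcal N$ is finite. By (7), $v^{(j)}=k^{(j)}*v+O(n^{-10}\chi)$. The function $\log\Omega$ is $T$-Lipschitz, so Young's inequality yields
$$\|\Omega v^{(j)}\|_2+\|\Omega v^{(j)}\|_\infty\le CT^{12}\mathcal N\qquad(j\le3). \tag{8}$$

*Step 3: The localized first-order condition.* The identity $\theta\varphi(x-\theta)=(x+\partial_x)\varphi(x-\theta)$ gives
$$D=v/\chi+\sigma^{-2}\{v+2(x-t)v'+v''\}. \tag{9}$$
The last term is at most $(\sigma\chi)^{-1}(|v|+|v'|+|v''|)$ in absolute value. By (8), $\int vD/q\ge\mathcal N^2/4-n^{-4}$.

On the other hand, $\int\chi u\,d\mu=\int v\,d\rho$, so (4) and (5) give
$$\int\chi u\,dG_*+\int\frac{vD}q=\int\frac vq\,d\xi-\int\frac{v\,(q-\widehat p)}q .$$
Use (6), (8), the bound $0\le q-\widehat p\le\sqrt{q/n}$, and Cauchy–Schwarz with $\int\chi=\pi\sigma$. The right side is then at most $T^Cn^{-1/2}\mathcal N$. Hence $\mathcal N\le T^Cn^{-1/2}$ and $\int\chi u\,dG_*\le T^C/n$.

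Evaluating (9) and its derivative at $t$ gives $|D(t)|+|D'(t)|\le T^C\sqrt{q(t)/n}$. Since $q\le p_*+|D|+1/n$, this implies $q\le T^C(p_*+1/n)$ and completes the proof. ∎

### A.2 Consequences of domination

From here on Assumption 2.1 holds. Put
$$\bar p=p_*+1/n,\qquad \eta=(\widehat p-\bar p)\rho,\qquad\text{so that}\qquad D-\bar p\rho=\xi+\eta. \tag{10}$$
By (2), all derivatives of $\log\bar p$ are bounded uniformly in $n$. The preceding proof gives $T^{-C}\bar p\le q\le T^C\bar p$. We also have
$$|D|+|D'|\le T^C\sqrt{\bar p/n},\qquad \widehat p\le T^C\bar p,\qquad 0\le u\le\frac{T^C}{n\bar p}. \tag{11}$$
For the last bound, Assumption 2.1, Proposition 3.1 and $u\le1$ give $\int_t^{t+1}u\bar p\le T^C/n$. The pointwise bound follows because $u=k*u+O(n^{-9})$ by (7).

Combining (5), (6) and (11),
$$\Big|\int h\,d\rho\Big|\le\frac{T^C}{\sqrt n}\int\frac{|h|+|h'|}{\sqrt{\bar p}},\qquad \Big|\int h\,d\eta\Big|\le\frac{T^C}n\int(|h|+|h'|). \tag{12}$$

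### A.3 Localization in frequency

Define the windowed Fourier transform
$$Vh(x,\omega)=\int\varphi(x-y)e^{i\omega(x-y)}h(dy)=e^{-\omega^2/2}(\varphi*h)(x-i\omega).$$
For a Schwartz function $h$ and $\nu\in\{\rho,D\}$, Plancherel's theorem in $\omega$ gives
$$\sqrt\pi\int h\,d\nu=\iint\overline{V\nu}\;Vh\,dx\,d\omega. \tag{13}$$

We also need a form of the reproducing formula of Bargmann (1961). If $\chi$ is entire and $|\chi(x+iy)|\le Ce^{|y|}$, then
$$\sqrt\pi\int\chi u\,d\mu=\iint\chi(x+i\omega)\,\overline{V\rho}(x,\omega)\,VD(x,\omega)\,dx\,d\omega. \tag{14}$$
To verify it, put $z=x+i\omega$. The integrand equals $(\chi u)(z)(\varphi_2*\mu)(\bar z)e^{-\omega^2}$. By (3), Fubini's theorem and translation, it suffices to treat $\mu=\delta_0$. In that case $\varphi_2(\bar z)e^{-\omega^2}=(2\sqrt\pi)^{-1}e^{z^2/4}e^{-|z|^2/2}$, and the mean value property proves (14).

Let $\mathbb S=\{0\le\operatorname{Im}z\le T\}$. Let $U$ be the bounded harmonic function on $\mathbb S$ with
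$$U(x)=\log\bar p(x),\qquad U(x+iT)=\tfrac12\log\bar p(x),$$
and let $\Lambda$ be analytic on $\mathbb S$ with $|\Lambda|=e^U$. For $j\ge1$,
$$|\partial_x^jU|\le C_j,\qquad \partial_yU=\frac{\log(1/\bar p(x))}{2T}+O(\log T),\qquad |\partial_x^j\partial_yU|\le C_j\log T. \tag{15}$$
The first bound follows from the Poisson formula. The interior gradient estimate then gives $|U_{yy}|=|U_{xx}|\le C/\max\{1,\operatorname{dist}(z,\partial\mathbb S)\}$. So $U_y$ differs from its mean along a vertical segment by $O(\log T)$, which is the second bound. The same argument applied to $\partial_x^jU$ gives the third.

**Lemma A.1.** The function $\Phi(z)=n\,u(z)e^{iTz}\Lambda(z)$ satisfies $|\Phi|\le T^C$ on $\mathbb S$. For all $x$ and $\omega$,
$$|V\rho|\le\frac{T^C(1+|\omega|)}{\sqrt{n\bar p(x)}},\qquad |VD|\le T^C\sqrt{\frac{\bar p(x)}n}\,\min\{1,e^{T-|\omega|}\}. \tag{16}$$
For $|\omega|\le T$, with $\lambda(x)=C\log T+T^{-1}\log(1/\bar p(x))$,
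$$|V\rho|\le\frac{T^C}{\sqrt{n\bar p(x)}}\exp\Big\{-\tfrac12(T-|\omega|)^2+\lambda(x)(T-|\omega|)\Big\}. \tag{17}$$

*Proof.* The first bound in (16) follows from (12). At $\omega=T$ it gives $|u(x+iT)|\le T^C\bar p(x)^{-1/2}$. Together with (11), this bounds $|\Phi|$ by $T^C$ on both edges of $\mathbb S$.

By (3) and (11), the same bound holds on both edges for
$$\Psi(z)=n^{-1/2}D(z-iT)e^{-iTz}/\Lambda(z).$$
Both functions are bounded on $\mathbb S$, so the maximum principle extends these bounds to the strip.

The bound on $\Phi(x+i|\omega|)$ and (15) give (17). Since $U_y\ge-C\log T$, the bound on $\Psi(y+i(T-1))$ gives $|D(y\pm i)|\le T^Ce^T\sqrt{\bar p(y)/n}$. Shifting the contour in the definition of $VD$ by $\mp i$ produces the factor $e^{T-|\omega|}$ in (16). The bound without that factor follows from (11). ∎

## Appendix B. Proofs for Section 3

Fix $\varepsilon\in(0,1/10)$ and a large constant $A$. New exponents may depend on $A$, but those of Appendix A do not. Put
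$$w=T^\varepsilon,\quad \ell=w^2,\quad L=T^{1+\varepsilon/2},\quad L'=T^{1+\varepsilon/4},\quad I=[T-3w,T+3w].$$
Let $\mathcal B=\{p_*\ge T^{-A}\}$, and let $\mathcal B_a$ be its $a$-neighborhood. By (2), the set $\mathcal B_{2L}$ is covered by $T^C$ unit intervals. On it, $\bar p\ge e^{-CL}$ and $\lambda=o(w)$.

Choose a cutoff $\kappa$ with bounded derivatives that equals one on $\mathcal B_L$ and is supported in $\mathcal B_{L+2}$. Define the normalized error and residual by $D^\circ=\sqrt{n/\bar p}\,D$ and $\rho^\circ=\sqrt{n\bar p}\,\rho$.

### B.1 The critical frequency band

**Lemma B.1.** The functions $\mathcal F(\kappa\rho^\circ)$ and $\mathcal F(\kappa D^\circ)$ are bounded by $T^C(1+|s|)$. The first is negligible for $|s|\le T-2w$, and the second for $|s|\ge T+2w$.

*Proof.* The bounds follow from (11) and (12). For $h(y)=\kappa(y)\bar p(y)^{\pm1/2}e^{-isy}$, integration by parts gives
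$$|Vh(x,\omega)|\le C_N\,\bar p(x)^{\pm1/2}(1+|\omega+s|)^{-N}e^{-\operatorname{dist}(x,\operatorname{supp}\kappa)} .$$
Insert this in (13). By (16), the regions $x\notin\mathcal B_{2L}$ and $|\omega+s|\ge w$ contribute negligibly after multiplication by $\sqrt n$. On the remaining region, use (17) for $\rho$ and (16) for $D$. ∎

We will use the windows $\phi_x^\pm(y)=\varphi(x-y)\{\bar p(y)/\bar p(x)\}^{\pm1/2}$. After translation by $x$ they form a bounded set of Schwartz functions, and
$$\sqrt{n/\bar p(x)}\;VD=e^{i\omega x}\mathcal F(\phi_x^+D^\circ)(\omega),\qquad \sqrt{n\bar p(x)}\;V\rho=e^{i\omega x}\mathcal F(\phi_x^-\rho^\circ)(\omega). \tag{18}$$
For $x\in\mathcal B_{L/2}$ and $|\omega|\le2T$, inserting $\kappa$ in (18) causes a negligible error. Multiplication by $\phi_x^\pm$ convolves the Fourier transform with a kernel that is $O((1+|s|)^{-N})$ for every $N$. Interactions between frequencies at distance at least $w$ are therefore negligible.

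**Lemma B.2 (Amplitude in the critical band).** With probability tending to one, uniformly over $\mathcal G(c_0)$, we have $|VD(x,\omega)|\le w^3n^{-1/2}$ for all $x\in\mathcal B$ and $|\omega|\in I$.

*Proof. Step 1: Band-pass components.* Let $\beta(s)=\beta_0((s-T)/w)$, where $\beta_0$ is smooth, equals one on $[-4,4]$ and vanishes outside $[-5,5]$. Put $k_\beta=\mathcal F^{-1}\beta$, and define
$$d=k_\beta*(\kappa D^\circ),\qquad b=k_\beta*(\kappa\rho^\circ).$$
These functions and their first derivatives are bounded by $T^C$.

By (10), $d-b=k_\beta*\{\kappa\sqrt{n/\bar p}\,(\xi+\eta)\}$. The $\eta$ term is negligible by (12). At each point, the $\xi$ term is a sum of independent centered variables bounded by $n^{-1/3}$, with total variance at most $C\|k_\beta\|_2^2\le Cw$. By Bernstein's inequality, it exceeds $w/2$ in modulus with probability at most $4e^{-cw}$. A union bound over a grid of $T^C$ points shows that, with probability tending to one,
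$$|d-b|\le w\quad\text{on }\mathcal B_L. \tag{19}$$

Let $x\in\mathcal B_{L/2}$. For $\omega\in I$ we may replace $D^\circ,\rho^\circ$ by $d,b$ in (18), with negligible error. By Lemma B.1, $\mathcal F(\phi_x^+d)$ has negligible $L^2$ norm to the right of $I$, and $\mathcal F(\phi_x^-b)$ has negligible $L^2$ norm to the left of $I$. Plancherel's theorem therefore gives, up to negligible errors,
$$n\int_I\overline{V\rho}\,VD\,d\omega=2\pi\int\varphi(x-y)^2\,\bar b(y)d(y)\,dy, \tag{20}$$
$$n\int_I|V\rho|\,|VD|\,d\omega\le C\int\varphi(x-y)\,(|b|^2+|d|^2)(y)\,dy. \tag{21}$$

*Step 2: The analytic weight.* Let $\psi=\psi_0*\psi_0$, where $\psi_0$ is a smooth even probability density supported in $[-\frac12,\frac12]$. Define
$$\chi(z)=\int\frac{\psi(\ell s)}{\cosh(Ts)}\,e^{isz}\,ds .$$
Both $\psi$ and $1/\cosh$ are positive definite, so $\chi\ge0$ on $\mathbb R$. Since $e^{-Ts}/\cosh(Ts)=1-\tanh(Ts)$,
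$$\operatorname{Re}\chi(x+iT)=\ell^{-1}\mathcal F\psi(x/\ell)\ge c\,\ell^{-1}\mathbf 1\{|x|\le\ell\}. \tag{22}$$
Repeated integration by parts gives
$$|\chi(x+i\omega)|\le C_N\,e^{(|\omega|-T)_+/\ell}\Big(1+\frac{|x|}{T+|\omega|}\Big)^{-N}. \tag{23}$$
For $|\omega-T|\le\ell$, the function $\psi(\ell s)e^{-s(\omega-T)}(1-\tanh Ts)$ has $L^1$ norm $O(1/\ell)$ and total variation $O(1)$. This and Cauchy's estimate give, for $\omega\in I$,
$$|\chi(x+i\omega)|\le\frac C{\ell+|x|},\qquad |\chi(x+i\omega)-\chi(x+iT)|\le\frac{C}{w(\ell+|x|)}. \tag{24}$$

*Step 3: Iteration.* Define
$$M(a)^2=\sup_{t\in\mathcal B_a}\frac1\ell\int_{|y-t|\le\ell/2}|d(y)|^2\,dy .$$
Let $a\le L/4$ and $t\in\mathcal B_a$, and write $M'=M(a+2L')$. Apply (4) and (14) to $\chi(\cdot-t)$, and multiply by $n$. By (16), (17) and (23), the integral outside $\{|x-t|\le L',\ |\omega|\in I\}$ is negligible. The contributions of $\omega$ and $-\omega$ are complex conjugates. Hence
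$$\operatorname{Re}\int_{|x-t|\le L'}\int_I\chi(x-t+i\omega)\;n\,\overline{V\rho}\,VD\,d\omega\,dx\le1 .$$

Replace $\chi(x-t+i\omega)$ by $\chi(x-t+iT)$. By (19), (21) and (24), summing over intervals of length $\ell$, the error is at most $Cw^{-1}(M'^2+w^2)\log T$.

Next use (20) and write $\bar bd=|d|^2+O(w|d|)$. The second term contributes at most $CwM'\log T$. The first term is real, so only $\operatorname{Re}\chi$ acts on it, and (22) applies. Taking the supremum over $t$,
$$M(a)^2\le C\log T\,\{wM'+w^{-1}(M'^2+w^2)\}\le w^{-1/2}M(a+2L')^2+w^3 .$$
We have $M\le T^C$ and $L/L'\to\infty$, so a bounded number of iterations gives $M(0)^2\le3w^3$. For $x\in\mathcal B$ it follows that $|\mathcal F(\phi_x^+d)|\le C\sqrt{\ell w^3}=Cw^{5/2}$. The lemma now follows from (18) and conjugation. ∎

### B.2 Proofs of the density theorems

**Proof of Theorem 3.2.** Let $J_n=[-T+3w,T-3w]$. We first show that, with probability tending to one,
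$$\sup_x\int(1+|\omega|)^j\,|VD-\mathbf 1_{J_n}(\omega)V\xi|\,d\omega\le C_jw^4T^jn^{-1/2}. \tag{25}$$
Let $x\in\mathcal B$. For $\omega\in J_n$, (10) gives $VD-V\xi=V(\bar p\rho)+V\eta$. Here $\sqrt n\,V\eta$ is negligible by (12). Also $\sqrt{n/\bar p(x)}\,|V(\bar p\rho)|=|\mathcal F(\phi_x^+\rho^\circ)|$ is negligible by Lemma B.1. Lemma B.2 handles $|\omega|\in I$, and (16) handles $|\omega|>T+3w$.

For $x\notin\mathcal B$, (6) and (16) bound the integral by $C_jT^{j+C}\sqrt{\bar p(x)/n}$, with $C$ independent of $A$. Taking $A$ large proves (25).

Now put $\widetilde D=\widetilde p_n-p_*$. Its Fourier transform equals $\mathcal F\xi$ on $[-T,T]$ and $-\mathcal Fp_*$ elsewhere. We have
$$|Vh(x,\omega)|\le\int|\mathcal Fh(s)|\varphi(s-\omega)\,ds,\qquad \mathbb E|\mathcal F\xi(s)|\le n^{-1/2},\qquad |\mathcal Fp_*(s)|\le e^{-s^2/2}.$$
Therefore
$$\mathbb E\int(1+|\omega|)^j\sup_x|V\widetilde D-\mathbf 1_{J_n}V\xi|\,d\omega\le C_jwT^jn^{-1/2}.$$
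Fourier inversion applied to $\varphi(x-\cdot)h$ gives $|h^{(j)}(x)|\le C_j\int(1+|\omega|)^j|Vh(x,\omega)|\,d\omega$. Taking $h=D-\widetilde D$ proves the theorem with $4\varepsilon$ in place of $\varepsilon$. All bounds depend on $G_*$ only through $c_0$. ∎

**Proof of Theorem 3.3.** Let $j\in\{0,1\}$. The bias of $\widetilde p_n^{(j)}(x)$ is at most $\int_{|s|>T}|s|^je^{-s^2/2}ds=O(n^{-1/2})$. Plancherel's theorem gives $\|K_n^{(j)}\|_2^2=T^{2j+1}/\{(2j+1)\pi\}$, and this mass concentrates at the origin. Since $p_*$ and $p_*'$ are bounded by absolute constants,
$$n\operatorname{Var}\widetilde p_n^{(j)}(x)=T^{2j+1}\Big\{\frac{p_*(x)}{(2j+1)\pi}+o(1)\Big\}$$
uniformly in $G_*$. Also $\|K_n^{(j)}\|_\infty\le T^{j+1}$, so the Berry–Esseen theorem gives uniform asymptotic normality.

Theorem 3.2 with $\varepsilon<1/2$ transfers this to $\widehat p_n^{(j)}(x)$. Finally, $\widehat m_n(x)-m_*(x)=D'(x)/\widehat p_n(x)+O_P(\sqrt{T/n})$. ∎

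**Proof of Theorem 3.4.** Let $S$ be smooth and nonincreasing, equal to one on $(-\infty,-1]$ and to zero on $[1,\infty)$. Put
$$S_t(y)=S(T^{3/4}(y-t)),\qquad h_t=S_t\,\widehat p-\varphi*(\mathbf 1_{(-\infty,t]}\widehat G).$$
Since $u$ vanishes on the support of $\widehat G$, we have $\int S_t\,d(\widehat P_n-P_n)=\int h_t\,d\rho$.

We have $|\varphi^{(j)}|\le C_j\varphi_2$ and $\varphi_2*\widehat G=\varphi*\widehat p\le T^C\bar p$. Moreover, $(y-\theta)^2\ge(y-t)^2+(t-\theta)^2$ whenever $t$ separates $y$ from $\theta$. These facts give
$$|h_t^{(j)}(y)|\le C_jT^{C+3j/4}\,\bar p(t)\,e^{-(y-t)^2/4}.$$
For $t\notin\mathcal B$ and $A$ large, (12) gives $\sqrt n|\int h_t\,d\rho|\le1/T$.

For $t\in\mathcal B$, the quantity $\sqrt n\int h_t\,d\rho$ equals $\int h_t\bar p^{-1/2}\,d(\kappa\rho^\circ)$ up to a negligible error. The Fourier transform of $h_t\bar p^{-1/2}$ is at most $C_NT^C(1+|s|T^{-3/4})^{-N}$. By Lemma B.1, the integral is negligible.

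It remains to remove the smoothing. Let $a_t=S_t-\mathbf 1_{(-\infty,t]}$. Asymptotic equicontinuity of the empirical process gives $\sup_t|\int a_t\,d\xi|=o_P(n^{-1/2})$. By Theorem 3.2, $D=K_n*\xi+O_P(T^\varepsilon n^{-1/2})$ uniformly. In addition,
$$\mathbb E\|K_n*\xi\|_4^4\le3n^{-2}\|K_n^2*p_*\|_2^2+16n^{-3}\|K_n\|_4^4\le CT^2n^{-2}.$$
Since $\|a_t\|_1\le2T^{-3/4}$ and $\|a_t\|_{4/3}\le2T^{-9/16}$, Hölder's inequality yields $\sup_t|\int a_tD|=O_P(T^{-1/16}n^{-1/2})$. ∎

## Appendix C. Proofs for Section 4

Assumption 2.2 is now in force, and constants may depend on $g$. Note that $g$ is bounded and Lipschitz. All statements hold with probability tending to one. Put $R=T^{1/3}$, $Q=T^{1/10}$ and $\gamma_j=\widehat\theta_{j+1}-\widehat\theta_j$.

### C.1 The NPMLE as a quadrature rule

**Lemma C.1.** Uniformly in $t$:

(i) $T|\widehat G(t)-G_*(t)|\le\pi g(t)+o(1)$;

(ii) $|\widehat G(t)-G_*(t)|\le C_N\{g(t)/T+T^{-N}\}$ for each $N\ge2$;

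(iii) if $|t|\le3R$, some atom of $\widehat G$ lies within $\pi T^{-1}(1+CR/T)$ of $t$.

*Proof.* Choose an even Schwartz kernel $k_1$ with $\mathcal Fk_1(s)=e^{s^2/2}$ for $|s|\le T-0.9$, cut off smoothly at $|s|=T-0.8$. Then $\|k_1\|_1\le T^C\sqrt n\,e^{-0.8T}$.

Suppose that $h'\in L^1$ and that $h$ has spectrum in $[1-T,T-1]$. Then $h=\varphi*k_1*h$, and Theorem 3.4 gives
$$\Big|\int h\,d\mu\Big|=\Big|\int(k_1*h')(\widehat F_n-F_*)\Big|\le e^{-T/2}\|h'\|_1. \tag{26}$$

(i) Beurling's construction (Vaaler, 1985) provides functions $b^-\le\mathbf 1_{(-\infty,0]}\le b^+$ with spectrum in $[-1,1]$, integrable derivatives, and $\int|b^\pm-\mathbf 1_{(-\infty,0]}|=\pi$. Apply (26) to $b^\pm((T-1)(\cdot-t))$.

(ii) Let $k_0$ be a Schwartz probability density that has spectrum in $[-1,1]$ and is positive on $[-1,1]$. Repeat the argument with
$$b^\pm(s)=\int_s^\infty k_0\ \pm\ C_N\sum_{i\in\mathbb Z}(1+|i|)^{-N}k_0(s-i).$$
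These functions enclose the indicator and differ from it by $O((1+|s|)^{-N})$.

(iii) For $\delta\in[0,1]$, put
$$\psi_\delta(s)=(\pi^2+\delta-s^2)\frac{\cos^2(s/2)}{(\pi^2-s^2)^2}.$$
This function has spectrum in $[-1,1]$ and is $O((1+s^2)^{-1})$. Poisson summation over $\pi+2\pi\mathbb Z$ gives $\int\psi_0=0$, so $\int\psi_\delta=c\delta$ with $c>0$.

Let $m=\lceil C_1R\rceil$ and $\tau=T-1-2m$, and define
$$h(\theta)=\psi_\delta(\tau(\theta-t))\Big\{\frac{\sin(\theta-t)}{\theta-t}\Big\}^{2m}.$$
We have $g(t)\ge e^{-CR}$, while the last factor is at most $0.85^{2m}$ for $|\theta-t|\ge1$. For $|\theta-t|\le1$, its product with $g(\theta)/g(t)$ is $1+O(\sqrt m\,|\theta-t|)$. For large $C_1$, (26) therefore gives
$$\frac\tau{g(t)}\int h\,d\widehat G=c\delta+O(R/T).$$
This is positive when $\delta$ is a large multiple of $R/T$. Since $h\le0$ outside $|\theta-t|\le\sqrt{\pi^2+\delta}/\tau$, that interval contains an atom. ∎

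### C.2 Counting the atoms

To bound the number of zeros of $u$, we must show that $u$ is not too small. We do so by exhibiting a component of the noise that the fitted density cannot absorb.

**Lemma C.2.** There is $x_0\in[-2T,2T]$ with $|\Phi(x_0+iT/2)|\ge e^{-2Q}$.

*Proof. Step 1: A lower bound on the residual.* Define the deterministic functions
$$\Gamma(z)=\exp\{Q(2iz/T-z^2/T^2)\},\qquad h(z)=e^{iTz}\Lambda(z+iT)\Gamma(z)\quad(-T\le\operatorname{Im}z\le0).$$
On $\mathbb R$ we have $|h|=\sqrt{\bar p}\,e^{-Qx^2/T^2}$. By (15),
$$|(e^{-iTx}h)^{(j)}|\le C_j(\log T)^j\sqrt{\bar p(x)}\,e^{-|x|/T}. \tag{27}$$

The function $h/\bar p$ extends analytically to $\mathbb S$ as $e^{iTz}\Gamma(z)/\overline{\Lambda(\bar z+iT)}$. On the upper edge its modulus is $(n\bar p(x))^{-1}e^{-Q-Qx^2/T^2}$. Move the contour to that edge and use (3) and (11). This gives
$$\sqrt n\,\Big|\int hD/\bar p\Big|\le T^Ce^{-Q},$$
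and the same bound holds with $p_*$ in place of $D$.

By (12) and (27),
$$\sqrt n\,\Big|\int(h/\bar p)\,d\eta\Big|\le T^C\int e^{-|x|/T}(n\bar p)^{-1/2}dx .$$
This is negligible, because $n\bar p\ge1$ everywhere and $n\bar p\ge\sqrt n$ for $|x|\le T^{3/2}$.

Finally, $\sqrt n\int(h/\bar p)\,d\xi$ is a sum of independent centered variables bounded by $2$. Its variance is $\int|\Gamma|^2p_*/\bar p-o(1)$, which tends to infinity. The Berry–Esseen theorem, applied to its real or imaginary part, shows that its modulus tends to infinity in probability. By (10),
$$\sqrt n\,\Big|\int h\,d\rho\Big|\ge1. \tag{28}$$

*Step 2: Moving to the middle of the strip.* Expand (28) by (13), and put $w_0=T^{1/30}$. By (27),
$$|Vh(x,\omega)|\le C_N\sqrt{\bar p(x)}\,e^{-|x|/T}\Big(\frac{\log T}{|\omega-T|}\Big)^N .$$
In view of (16), the frequencies $|\omega-T|\ge w_0$ contribute negligibly.

For the other frequencies, put $H=\varphi*h$. A contour shift gives
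$$\int\overline{V\rho}\,Vh\,dx=e^{-\omega^2}\int u(x+iT/2)\,H(x+iT/2-2i\omega)\,dx .$$
Move the integral defining $H$ to the line $\operatorname{Im}y=-T/2$. Since $|U_x|\le C$,
$$|H(x+iT/2-2i\omega)|\le Ce^{(2\omega-T)^2/2+T^2/2}\,|\Lambda(x+iT/2)|\,e^{5Q/4-Qx^2/(2T^2)} .$$
On the middle line, $|u\Lambda|=e^{-T^2/2}|\Phi|$. Also $(2\omega-T)^2/2-\omega^2=(\omega-T)^2-T^2/2$. Thus (28) implies
$$1\le Cw_0\,e^{w_0^2+5Q/4}\int|\Phi(x+iT/2)|\,e^{-Qx^2/(2T^2)}\,dx .$$
Since $|\Phi|\le T^C$ and $w_0^2=o(Q)$, the range $|x|>2T$ contributes $o(1)$. The range $|x|\le2T$ would also contribute $o(1)$ if the lemma failed. ∎

**Lemma C.3.** $\displaystyle\sum_{|\widehat\theta_j|\le R}\Big|1-\frac{T\gamma_j}{2\pi}\Big|\le CT^{4/5}$.

*Proof.* By Lemma A.1, $Y=C\log T-\log|\Phi|$ is nonnegative and superharmonic in $\mathbb S$. By Lemma C.2, $Y(x_0+iT/2)\le3Q$.

For $0<y\le T/4$, consider the strip $\{y<\operatorname{Im}z<T\}$. Its Poisson kernel at $x_0+iT/2$ is at least $c/T$ on the part $|x|\le T$ of the lower edge. Hence
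$$\int_{-T}^TY(x+iy)\,dx\le CTQ. \tag{29}$$
Because $u$ is real on $\mathbb R$,
$$\log|u(x+iy)|=\text{const}+T|y|-U(x+i|y|)-Y(x+i|y|)\qquad(|y|\le T).$$

Let $\zeta\ge0$ be smooth, equal to one on $[-1,1]$ and supported in $[-2,2]$. Put $\Theta(x+iy)=\zeta(x/R)\zeta(y/R)$. Counting zeros with multiplicity,
$$2\pi\sum_{u(z)=0}\Theta(z)=\iint\log|u|\;\nabla^2\Theta=2T\int\zeta(x/R)\,dx+O(R\log T)+O(TQ/R).$$
The main term comes from $T|y|$. The first error comes from the oscillation of $U$, bounded by (15). The second comes from (29) and $|\nabla^2\Theta|\le CR^{-2}$.

By (1), every atom is a zero of multiplicity at least two. Therefore
$$\sum_j\zeta(\widehat\theta_j/R)\le\frac T{2\pi}\int\zeta(x/R)\,dx+CT^{4/5}. \tag{30}$$
By Lemma C.1(iii), the integral equals $\sum_j\zeta(\widehat\theta_j/R)\gamma_j+O(1/T)$. So
$$\sum_j\zeta(\widehat\theta_j/R)\Big(1-\frac{T\gamma_j}{2\pi}\Big)\le CT^{4/5}.$$
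Again by Lemma C.1(iii), each bracket is at least $-CR/T$. By (30), the negative terms sum to $O(R^2)=O(T^{2/3})$, and the lemma follows. ∎

### C.3 Proofs of the main results

**Proof of Theorem 4.1.** Summing $1-T\gamma_j/(2\pi)$ over the atoms in $J$ gives the count.

Call a gap *regular* if $|1-T\gamma_j/(2\pi)|\le T^{-1/10}$, and call an atom regular if both adjacent gaps are regular. By Lemma C.3, only $O(T^{9/10})$ atoms in $J$ are not regular.

On a regular gap, $\widehat G$ is constant while $G_*$ increases by $(2\pi+o(1))g(\widehat\theta_j)/T$. By Lemma C.1(i), their difference stays within $\pm(\pi+o(1))g(\widehat\theta_j)/T$. The two distribution functions must therefore cross within $o(1/T)$ of the midpoint of the gap.

Hence, for a regular atom, $M_n^{-1}(\{\widehat\theta_j\})$ is an interval with endpoints
$$\widehat\theta_j\pm\frac{\pi+o(1)}T. \tag{31}$$
Its $G_*$-mass is $\widehat\pi_j=(2\pi+o(1))g(\widehat\theta_j)/T$. ∎

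**Proof of Theorem 4.2.** The disjoint intervals (31) cover any fixed bounded interval up to a set of length $o(1)$. On each of them, $g$ is constant up to a factor $1+o(1)$. This proves the uniform limit law.

For the supremum distance, Lemma C.1(i) gives the upper bound. The jump of $\widehat G$ at a regular atom near a maximizer of $g$ gives the lower bound.

For the last claim, write $T^rW_r^r=\int|T(M_n(\theta)-\theta)|^r\,dG_*(\theta)$, and fix a large $A$. On $\{g\ge T^{-A}\}$, Lemma C.1(ii) gives $T|M_n(\theta)-\theta|\le C_A$. The $G_*$-mass of this set tends to one, so its contribution converges to
$$\frac1{2\pi}\int_{-\pi}^{\pi}|s|^r\,ds=\frac{\pi^r}{r+1}.$$

Splitting at $|\theta|=T^{A/2}$ shows that $G_*(g<T^{-A})\le CT^{-A/2}$. By (1) and $\widehat p(X_i)\ge\varphi(0)/n$, splitting at $|\theta-X_i|=3T$ gives
$$\int|\theta|^{r'}d\widehat G=\frac1n\sum_i\int|\theta|^{r'}\frac{\varphi(X_i-\theta)}{\widehat p(X_i)}\,d\widehat G(\theta)\le\frac Cn\sum_i(|X_i|+T)^{r'}=O_P(T^{r'}).$$
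By Hölder's inequality, the set $\{g<T^{-A}\}$ contributes $O_P(T^{2r-A(1-r/r')/2})$. This tends to zero for large $A$. ∎

## Appendix D. Proofs for Section 5

Corollary 5.1 follows from Theorem 3.3 and Slutsky's lemma.

**Proof of Proposition 5.2.** Attainment follows from the uniformity in Theorem 3.3. For the lower bound, take $j=0$ for the density and $j=1$ for the posterior mean. Fix $v>1$ and set
$$\tau=(1-1/v)T,\qquad k_v(y)=e^{-y^2/(2v)}\frac{\sin\tau y}{\pi y},\qquad h(y)=k_v^{(j)}(x-y).$$

The function $e^{i\omega y-y^2/(2v)}$ is the convolution of $\varphi$ with a function of modulus $C_v\exp\{(v\omega^2-y^2)/(2(v-1))\}$. Integrating over $|\omega|\le\tau$ shows that $h=\varphi*a$ for a real function $a$ satisfying
$$|a(\theta)|\le T^Cn^{(1-1/v)/2}e^{-(\theta-x)^2/(2v)} .$$
Also $\int a=\int h=O(1)$. For $s\in\mathbb R$, define
$$G_s=G_*+s\,n^{-1/2}T^{-j-1/2}\Big(a(\theta)\,d\theta-G_*\int a\Big).$$
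By Assumption 2.1 and (2), $dG_s/dG_*\to1$ uniformly for each fixed $s$. Thus $G_s\in\mathcal U$ for large $n$.

Put $\gamma=(1-1/v)^{2j+1}/\{(2j+1)\pi\}$. The score $T^{-j-1/2}(h/p_*-\int h)$ is bounded by $C\sqrt T$, and its variance tends to $\gamma/p_*(x)$. So the submodel is locally asymptotically normal with that information. Moreover,
$$\sqrt{n/T^{2j+1}}\,\{p_{G_s}^{(j)}(x)-p_*^{(j)}(x)\}\to\gamma s,$$
and $p_{G_s}(x)=p_*(x)$ when $j=1$.

The local asymptotic minimax theorem (van der Vaart and Wellner, 1996, Theorem 3.11.5) bounds the risk below by that of a centered normal variable. Its variance is $\gamma p_*(x)$ for the density and $\gamma/p_*(x)$ for the posterior mean. Letting $v\to\infty$ completes the proof. ∎

## References

Azaïs, J.-M., Gassiat, É. and Mercadier, C. (2009). The likelihood ratio test for general mixture models with or without structural parameter. *ESAIM Probab. Stat.* 13.

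Bargmann, V. (1961). On a Hilbert space of analytic functions and an associated integral transform. *Comm. Pure Appl. Math.* 14.

Davis, K. B. (1975). Mean square error properties of density estimates. *Ann. Statist.* 3.

Dedecker, J. and Michel, B. (2013). Minimax rates of convergence for Wasserstein deconvolution with supersmooth errors in any dimension. *J. Multivariate Anal.* 122.

Ghosal, S. and van der Vaart, A. W. (2001). Entropies and rates of convergence for maximum likelihood and Bayes estimation for mixtures of normal densities. *Ann. Statist.* 29.

Hundrieser, S. and Manole, T. (2026). Minimax optimality of the NPMLE for Gaussian mixtures in Hellinger distance. arXiv:2610.30109.

Ignatiadis, N. and Wager, S. (2022). Confidence intervals for nonparametric empirical Bayes analysis. *J. Amer. Statist. Assoc.* 117.

Jiang, W. and Zhang, C.-H. (2009). General maximum likelihood empirical Bayes estimation of normal means. *Ann. Statist.* 37.

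Kiefer, J. and Wolfowitz, J. (1956). Consistency of the maximum likelihood estimator in the presence of infinitely many incidental parameters. *Ann. Math. Statist.* 27.

Kim, A. K. H. (2014). Minimax bounds for estimation of normal mixtures. *Bernoulli* 20.

Lambert, D. and Tierney, L. (1984). Asymptotic properties of maximum likelihood estimates in the mixed Poisson model. *Ann. Statist.* 12.

Le, D., Pham, T., Rinaldo, A. and Ho, N. (2026). Weak limits of parameter estimation in strongly identifiable mixture models. arXiv:2610.25857.

Lindsay, B. G. (1983). The geometry of mixture likelihoods: a general theory. *Ann. Statist.* 11.

Nguyen, X. (2013). Convergence of latent mixing measures in finite and infinite mixture models. *Ann. Statist.* 41.

Polyanskiy, Y. and Wu, Y. (2020). Self-regularizing property of nonparametric maximum likelihood estimator in mixture models. arXiv:2008.08244.

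Soloff, J. A., Guntuboyina, A. and Sen, B. (2025). Multivariate, heteroscedastic empirical Bayes via nonparametric maximum likelihood. *J. R. Stat. Soc. B* 87.

Vaaler, J. D. (1985). Some extremal functions in Fourier analysis. *Bull. Amer. Math. Soc.* 12.

van de Geer, S. (1997). Asymptotic normality in mixture models. *ESAIM Probab. Stat.* 1.

van der Vaart, A. W. and Wellner, J. A. (1996). *Weak Convergence and Empirical Processes.* Springer.

Wang, X. and Li, Z. (2026). Sharp Hellinger risk of the multivariate Gaussian NPMLE. arXiv:2611.31728.

Wu, Y. and Yang, P. (2020). Optimal estimation of Gaussian mixtures via denoised method of moments. *Ann. Statist.* 48.

Zhang, C.-H. (2009). Generalized maximum likelihood estimation of normal mixture densities. *Statist. Sinica* 19.

Zhang, Y. and Volgushev, S. (2026). Adaptivity of the NPMLE to finitely discrete mixing distributions in Gaussian/Poisson mixtures. arXiv:2604.12087.
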